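\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\makeatletter \@addtoreset{equation}{section}\makeatother
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill$\blacksquare$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\wt}{\mathrm{wt}\,}
\newcommand{\ii}{\mathrm{i}}

\title{\bf A locally compact quantum groupoid for every Cartan domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\begin{minipage}[t]{4.6in}\small ABSTRACT: Let $G_0$ be a
simple real Lie group of Hermitian type and $0<q<1$. We construct a
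quantization of $G_0$ with a normal comultiplication and a two-sided
invariant Haar weight. It is a locally compact quantum groupoid over the
finite set $W/W_K$. The quantized coordinate algebra of $G_0$ is faithfully
represented by operators affiliated with it, and the comultiplication
extends the algebraic one. The construction is uniform and covers
$SU(m,n)$, $Sp(n,\mathbb R)$ and the exceptional cases. For $SU(n,1)$ the
groupoid contains the quantum unit ball, and its Haar weight restricts to the
invariant integral on the ball.
\end{minipage}\end{center}

\section{Introduction}

Function theory in quantum Cartan domains \cite{V} is governed by a real
form of the quantum enveloping algebra $U_q\mathfrak g$. The Berezin
transform on the quantum ball, introduced by Shklyarov and Zhang \cite{SZ},
is a typical example: it is defined and computed by means of an invariant
integral and the $U_q\mathfrak{su}_{n,1}$-symmetry. This symmetry is only
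infinitesimal. It acts on dense subspaces, and no group with a Haar measure
stands behind the invariant integral. In \cite{SZ} the lack of harmonic
analysis on non-compact quantum spaces is named as the main obstacle to
further progress. The most basic question here is whether the global symmetry
object exists at all.

For $SU(1,1)$ the question has a long history. Woronowicz \cite{W} showed
that the comultiplication of $SU_q(1,1)$ does not exist on the level of
Hilbert space operators. Korogodsky \cite{Ko} proposed to add a second
component to the group. Koelink and Kustermans \cite{KK} carried this out
and obtained a locally compact quantum group in the sense of \cite{KV}. De
Commer \cite{DC3} then derived their group from an action of $SU_q(2)$ on a
type I factor. For larger groups of Hermitian type, as far as we know, no
operator algebra with a comultiplication and a Haar weight has been
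constructed. The quantization in \cite{DC5} covers all real forms and gives a
$C^*$-algebra with a tensor product of representations, but it is based on
coideals and has no Hopf structure.

We construct such an operator algebra for every Cartan domain. The components
that have to be added are indexed by {\it pairs} of signatures. For
$SU(m,n)$, let $\eta_i$ run over the diagonal matrices with $m$ entries $1$
and $n$ entries $-1$. The sets
$$G_{ij}=\{\gamma\in SL_{m+n}(\C)\;|\;\gamma^*\eta_i\gamma=\eta_j\}$$
form a groupoid with isotropy group $SU(m,n)$. Classically this groupoid
carries no more information than the group. We show that it can be quantized
as a whole. In the resulting von Neumann algebra the characteristic functions
of the $G_{ij}$ are not central, so one cannot pass back to a single
component.

The method owes much to De Commer. The idea of obtaining a non-compact
quantum group from an ergodic action of a compact one on a type I factor is
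his \cite{DC1,DC2,DC3}. A general theory of this kind for groupoids is due
to Enock \cite{E2}. Twisted real structures on $U_q\mathfrak g$, their
unitary highest weight modules and the related reflection equation algebras
were studied in \cite{DC4,DCM,DCMo}. We do not rely on those results, and we
prove the special cases we need. What we claim as new is the resulting
quantization in all Hermitian types, with its coordinates and its relation to
the quantum ball.

The paper is arranged as follows. Section \ref{2} contains the definitions
and the main theorem. In Section \ref{3} we continue the $q$-weighted Bergman
modules to a {\it negative} value of the deformation parameter. This gives an
ergodic action of the compact quantum group on a sum of $|W/W_K|$ type I
factors. In Section \ref{4} we build the groupoid and its Haar weight from
this action. Section \ref{5} introduces the coordinates by means of the
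$R$-matrix and completes the proof. In Section \ref{6} we find the quantum
ball of \cite{SZ} and its invariant integral inside the groupoid.

Throughout, $0<q<1$. Tensor products of von Neumann algebras are spatial,
$\odot$ is the algebraic tensor product, and we use Sweedler's notation. For
weights and modular theory we refer to \cite{T}.

\section{Basic notions and the main theorem}\label{2}

This section fixes notation and explains what we mean by a quantization of
$G_0$.

\subsection{Quantized coordinate algebras}

Let $G$ be a simply connected complex simple group with Lie algebra
$\mathfrak g$, maximal torus $T$ and Weyl group $W$. Let $\alpha_p$ be the
simple roots, $\varpi_p$ the fundamental weights, $\rho$ their sum, and $Q_+$
the semigroup generated by the $\alpha_p$. Short roots have squared length
$2$. For a complex weight $\lambda$ we define $q^{2\lambda}\in T$ by
$\mu(q^{2\lambda})=q^{2(\lambda,\mu)}$. Every element of $T$ has a unitary
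part and a positive part.

An irreducible Cartan domain corresponds to a simple root $\alpha_0$ which
has coefficient $1$ in the highest root. Let $\mathfrak k$ be the Levi
subalgebra obtained by removing $\alpha_0$, and $W_K$ its Weyl group. Choose a
purely imaginary multiple $\lambda_0$ of $\varpi_0$ such that
$\eta=q^{2\lambda_0}$ satisfies $\alpha_0(\eta)=-1$. Then $\alpha(\eta)=1$
for the roots of $\mathfrak k$ and $\alpha(\eta)=-1$ for all other roots, so
$\eta^2$ is central. Since $G$ is simply connected, the stabilizer of $\eta$
in $W$ is generated by reflections, and hence equals $W_K$. Write
$$W\eta=\{\eta_i\}_{i\in I},\qquad \eta_0=\eta,\qquad
G_{ij}=\{\gamma\in G\;|\;\gamma^*\eta_i\gamma=\eta_j\},$$
where $*$ refers to the compact form. The group $G_0=G_{00}$ is the real form
of $G$ which acts on the domain.

Let $U=U_q\mathfrak g$ have the standard generators $E_p,F_p$ and $K_\mu$,
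with $\mu$ an integral weight \cite{J}. We put $K_p=K_{\alpha_p}$ and use
$$\Delta E_p=E_p\otimes1+K_p\otimes E_p,\qquad
\Delta F_p=F_p\otimes K_p^{-1}+1\otimes F_p,\qquad E_p^*=K_pF_p.$$
Then $S^2(\xi)=K_{-2\rho}\xi K_{2\rho}$. The adjoint action is
$\ad_\xi e=\xi_{(1)}eS(\xi_{(2)})$. The $R$-matrix is $R=D\Theta$, where $D$
multiplies vectors of weights $(\mu,\nu)$ by $q^{(\mu,\nu)}$, and
$\Theta-1$ is a sum of products of $F$'s tensored with products of $E$'s. It
satisfies
$$R\Delta=\Delta^{\rm op}R,\quad (\Delta\otimes\id)R=R_{13}R_{23},\quad
(\id\otimes\Delta)R=R_{13}R_{12},\quad R^*=R_{21}.$$

The letter $V$ always denotes a finite dimensional $U$-module of type 1 with
an orthonormal weight basis. Its matrix coefficients form a unitary matrix
$u=(u_{kl})$, and these span a Hopf $*$-algebra $\OO$. The algebra $U$ acts
on $\OO$ by right translations, $\partial_\xi u=u\xi$. We let $\OO(G_{ij})$
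be the algebra $\OO$ with the involution
\begin{equation}\label{dag}
u_{kl}^\dagger=\frac{\eta_i(\wt k)}{\eta_j(\wt l)}\,u_{kl}^*,\qquad
\mbox{so that}\qquad u^\dagger\eta_iu=\eta_j.
\end{equation}
Here $\eta_i(\mu)$ means $\mu(\eta_i)$, and the quotient equals $\pm1$. The
comultiplication is a $*$-homomorphism
$\OO(G_{ij})\to\OO(G_{ik})\odot\OO(G_{kj})$ for every $k$. In particular
$\OO(G_{00})$ is the usual Hopf $*$-algebra of the quantum group $G_0$.

Let $h$ be the Haar state of $(\OO,*)$, $(L^2,\Omega)$ its GNS space, and
$M=\OO''$. Put $\varkappa_k=q^{-2(\rho,\wt k)}$. The modular group of $h$,
and the composition $\theta$ of the unitary antipode with $*$, are given by
\begin{equation}\label{cpt}
\sigma^h_\tau(u_{kl})=(\varkappa_k\varkappa_l)^{\ii\tau}u_{kl},\qquad
\theta(u_{kl})=(\varkappa_l/\varkappa_k)^{1/2}u_{lk}.
\end{equation}
The map $\theta$ is an antilinear involutive $*$-automorphism of $M$ with
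$h\theta=\bar h$ and $\Delta\theta=(\theta\otimes\theta)\Delta^{\rm op}$; see
\cite{NT}.

\subsection{Locally compact quantum groupoids}

A {\it unimodular locally compact quantum groupoid over $I$} consists of the
following data.

i) A von Neumann algebra $\G$ with two commuting partitions of unity into
non-zero projections, $\{l_i\}_{i\in I}$ and $\{r_j\}_{j\in I}$.

ii) A normal injective coassociative $*$-homomorphism
$\Delta:\G\to\G\otimes\G$ with
$$\Delta(1)=\sum_kr_k\otimes l_k,\quad
\Delta(l_i)=(l_i\otimes1)\Delta(1),\quad
\Delta(r_j)=(1\otimes r_j)\Delta(1).$$

iii) A normal faithful semifinite weight $\varphi$ whose centralizer contains
all $l_i,r_j$, such that for $g\ge0$ with $\varphi(g)<\infty$
\begin{equation}\label{inv}
(\id\otimes\varphi)\Delta(g)=\sum_i\varphi(l_igl_i)\,l_i,\qquad
(\varphi\otimes\id)\Delta(g)=\sum_j\varphi(r_jgr_j)\,r_j.
\end{equation}

For $|I|=1$ this is a unimodular locally compact quantum group \cite{KV}. In
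general it is a measured quantum groupoid in the sense of Lesieur and Enock
\cite{L,E1}, with base $\C^I$ and the counting measure. Its two invariant
operator-valued weights are the right-hand sides of (\ref{inv}).

If $A$ is a closed operator affiliated with $\G$, then $\Delta(A)$ denotes
the closed operator whose graph projection is the image of that of $A$. This
operation commutes with taking adjoints.

\begin{theorem}\label{main}
For every irreducible Cartan domain there is a unimodular locally compact
quantum groupoid $(\G,\Delta,\varphi)$ over $I\simeq W/W_K$, acting on a
Hilbert space $\K$, with the following properties.

i) $\varphi(l_ir_j)=\infty$ for all $i,j$. In particular $l_ir_j\neq0$.

ii) For all $i,j$ there is a faithful $*$-representation $\pi$ of
$\OO(G_{ij})$ on a dense subspace $\D_{ij}\subset l_ir_j\K$. For $f\in\OO$
the closed extension $\hat f=\bigoplus_{ij}(\pi(f^\dagger)|_{\D_{ij}})^*$ of
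$\pi(f)$ is affiliated with $\G$.

iii) On $\bigoplus_{i,k,j}\D_{ik}\odot\D_{kj}$ one has
$\Delta(\hat f)=\sum\pi(f_{(1)})\otimes\pi(f_{(2)})$.
\end{theorem}

\section{Bergman modules with a negative parameter}\label{3}

Our goal here is an ergodic action of $(M,\Delta)$ on a sum of type I factors
indexed by $I$.

\subsection{Unitarity}

Consider $U$-modules with a complex highest weight $\lambda$. We call
$q^{2(\lambda+\rho)}\in T$ the {\it parameter} of the module. Put
$Z=Z^V=R_{21}R\in{\rm End}(V)\otimes U$. This matrix commutes with
$\Delta(U)$. The central element ${\rm tr}_V(K_{2\rho}Z)$ acts on a highest
weight module by the value of the character $\chi_V$ at its parameter. So the
central character determines the $W$-orbit of the parameter.

We call such a module {\it unitary} if it has a scalar product for which the
weight spaces are orthogonal, the $K_p^2$ are symmetric, and $E_p^*=K_pF_p$.
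Suppose that the unitary part of its parameter is $\eta_i$. Then on the tensor
product of $V$ with this module
\begin{equation}\label{Rstar}
R_{21}=R^*\eta_i,\qquad Z^*=\eta^{-2}Z,
\end{equation}
where $\eta_i$ and $\eta$ act on $V$. Indeed, $D=\vartheta|D|$ with
$\vartheta\in T$ acting on $V$ and $\vartheta^2=\eta_i$. On the module,
$K_\beta=\vartheta(\beta)|K_\beta|$. Write the $F$'s in the second leg of
$R_{21}$ in terms of the $K_pF_p$. The computation which gives $R^*=R_{21}$
for real weights then gives $(|D|\Theta)^*=R_{21}\vartheta^{-1}$. This is the
first formula, and the second follows from $Z=R^*\eta_iR$.

Let $H(t)$ be the generalized Verma module of scalar type whose highest weight
is a multiple of $\varpi_0$, with $K_0^2=t$ on the highest vector. For
suitable $t>1$ these are, up to the Chevalley involution, the modules
underlying the $q$-weighted Bergman spaces. We take $t=-1$ and highest weight
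$\lambda_0$. Call this module $H_0$. Its parameter is $s=\eta q^{2\rho}$. The
next statement is of the type considered in \cite{DC4}.

\begin{proposition}\label{unit}
The module $H_0$ is unitary.
\end{proposition}

\begin{pf}
Identify all $H(t)$ with one vector space by means of monomials in
$\tilde F_p=F_pK_p$. The commutation relations between $E_p$ and
$\tilde F_{p'}$ involve only $K_p^2$. Hence these operators and the
contravariant form depend polynomially on $t\in\mathbb R$, and they make sense
at $t=0$. If the form is degenerate, there is a singular vector of weight
$\lambda-\beta$ with $(\beta,\varpi_0)>0$.

Let $t<0$ and take $\lambda\in\lambda_0+\mathbb R\varpi_0$. Such a vector
gives $s'q^{-2\beta}=ws'$, where $s'$ is the parameter and $w\in W$. Comparing
unitary parts we get $w\in W_K$. Evaluating $\varpi_0$ we get
$(\beta,\varpi_0)=0$, a contradiction.

Let $t=0$. The quantum Casimir operator \cite[6.1]{Lu} is a series in the
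$\tilde F_p$ and $E_p$ which acts as $1$ on singular vectors. On the weight
space $\lambda-\beta$ it acts as $q^{2(\lambda+\rho,\beta)-(\beta,\beta)}$.
This is a constant times a positive power of $t$, so it vanishes at $t=0$.

Thus the form is non-degenerate for $t\le0$. For $\lambda=m\varpi_0$ with
$m\in\mathbb N$ it is positive semidefinite, since the simple quotient is
finite dimensional. Letting $m\to\infty$ we see that it is semidefinite, and so
definite, at $t=0$. By continuity it is positive definite for all $t\le0$.
\end{pf}

\subsection{An ergodic action}

Let $\mathcal A\subset U$ be the algebra generated by the entries of all
$Z^V$, and let $B$ be its image in ${\rm End}(H_0)$. By (\ref{Rstar}), $B$ is
a $*$-algebra. The adjoint action of $U$ on $\mathcal A$ and on $B$ is locally
finite. It corresponds to the $*$-coaction
\begin{equation}\label{coact}
\Gamma:B\to B\odot\OO,\qquad \Gamma(Z)=u^*Zu,\qquad
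(\id\otimes\xi)\Gamma=\ad_\xi.
\end{equation}
Invariant elements of $\mathcal A$ are central in $U$, so they are scalars in
$B$. In particular ${\rm tr}_V(K_{2\rho}Z^*Z)$ is a scalar. It is a positive
combination of the elements $Z_{kl}^*Z_{kl}$, so every $*$-representation of
$B$ is bounded.

Define a state on $B$ by $\omega(e)1=(\id\otimes h)\Gamma(e)$, and let $N$ be
the von Neumann algebra of its GNS representation. By the general theory of
ergodic actions \cite{B}, $\omega$ is faithful on $N$ and $\Gamma$ extends to
a normal action $N\to N\otimes M$ with
$(\omega\otimes\id)\Gamma=(\id\otimes h)\Gamma=\omega(\cdot)1$. The isotypic
components of $N$ are finite dimensional and lie in $B$. Moreover,
\begin{equation}\label{kms}
\omega(ee')=\omega(e'\,K_{-2\rho}eK_{2\rho}),\qquad e,e'\in B.
\end{equation}
To see this, lift $e,e'$ to $\mathcal A$. The invariant component of
$ee'-e'K_{-2\rho}eK_{2\rho}$ is central and has zero $q$-trace on every $V$.
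Hence it is zero.

\begin{proposition}\label{atomic}
One has $N=\bigoplus_{i\in I}B(\overline{H_i})$. Here $H_i$ is an infinite
dimensional simple unitary highest weight module whose parameter lies in $Ws$
and has unitary part $\eta_i$. For $i=0$ it is the module $H_0$ above.
Furthermore $\omega=\Tr(d\,\cdot)$, where $d$ is a positive multiple of
$|K_{-2\rho}|$ on each $H_i$.
\end{proposition}

\begin{pf}
{\it Step 1: the spectrum of the Cartan elements.} If $V$ has lowest weight
$-\mu$, the corresponding diagonal entry of $Z^V$ is $K_{-2\mu}$. For simple
$V$ the matrix $(\id\otimes\omega)Z$ is scalar. Taking its $q$-trace we obtain
$$\omega(K_{-2\mu})=\chi_\mu(s^{-1})/\chi_\mu(q^{-2\rho})$$
for dominant $\mu$. The point $s$ is regular. Apply the Weyl character formula
to the numerator and the product formula to the denominator, and expand:
\begin{equation}\label{mom}
\omega(K_{-2\mu})=C\sum_{w\in W}\sum_{\beta\in Q_+}{\rm sgn}(w)\,
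\mathfrak p(\beta)\,(\mu+\rho)\big(ws\cdot q^{-2\rho-2\beta}\big)^{-1}.
\end{equation}
Here $C\ne0$ is independent of $\mu$, and $\mathfrak p$ is Kostant's partition
function. The series converges absolutely.

The elements $\eta(\varpi_p)K_{-2\varpi_p}$ of $B$ are self-adjoint and
commute. Formula (\ref{mom}) says that their joint moments are those of an
atomic complex measure with bounded support in a real vector space. Such a
measure is determined by its moments, so it is their joint spectral measure
in the state $\omega$. Since $\omega$ is faithful, the GNS space is spanned by
joint eigenvectors. On these the $K_{-2\mu}$ are invertible, and $K_{2\mu}$
acts by the value of $\mu$ at a point $ws\cdot q^{-2\rho-2\beta}$.

{\it Step 2: highest weight modules.} The algebra $\mathcal A$ contains
$E_pK_{-2\varpi_p}$ and $\tilde F_pK_{-2\varpi_p}$, which are multiples of
$\ad_{E_p}K_{-2\varpi_p}$ and $\ad_{F_p}K_{-2\varpi_p}$. So its localization
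at the $K_{-2\mu}$ is the algebra generated by $E_p$, $\tilde F_p$ and
$K_{\pm2\mu}$. This localization acts on the span of the joint eigenvectors.
The relation $E_p^*=K_pF_p$ holds there, because it can be expressed by
relations in $B$.

The weights are bounded above. Hence every non-zero closed invariant subspace
contains a highest vector. This vector generates a unitary, and therefore
simple, highest weight module. Choosing a logarithm of its highest weight
makes it a $U$-module. Its closure is irreducible, since the commutant acts on
the highest line by scalars. Its parameter lies in $Ws$, by the central
character. Thus $N$ is a finite sum of type I factors, labelled by some points
of $Ws$.

{\it Step 3: each $\eta_i$ occurs at most once.} The points of $Ws$ with
unitary part $\eta_i$ form one orbit of the reflection group of the roots
$\alpha$ with $\alpha(\eta_i)=1$. For such a point $s'$ and such a root,
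$\alpha(s')=q^{m_\alpha(\alpha,\alpha)}$ with a non-zero integer $m_\alpha$.
Exactly one point of the orbit is dominant, in the sense that $m_\alpha>0$ for
all these $\alpha>0$.

Suppose a module $H'$ occurs whose parameter $s'$ has $m_\alpha<0$ for some
$\alpha>0$. The support of $\alpha^\vee$ is not of type $E_8$, $F_4$ or $G_2$,
so $\alpha^\vee$ has a coefficient equal to $1$. Hence there is a dominant
$\mu$ with $\langle\mu,\alpha^\vee\rangle=-m_\alpha$. Let $V$ have highest
weight $\mu$. Then $V\otimes H'$ contains a highest vector with the singular
parameter $s'q^{2\mu}$.

On the other hand, $V\otimes H_0$ has a filtration by generalized Verma
modules with parameters $sq^{2\nu}$, where $\nu$ is $\mathfrak k$-dominant. All
these parameters are regular. Now $\Delta(\mathcal A)\subset U\odot\mathcal A$,
and $H'$ is a module over the image $B$ of $\mathcal A$ in ${\rm End}(H_0)$.
So a polynomial in the elements ${\rm tr}_{V'}(K_{2\rho}Z^{V'})$ which
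vanishes on $V\otimes H_0$ also vanishes on $V\otimes H'$. This is a
contradiction.

{\it Step 4: each $\eta_i$ occurs.} Let $ws$ be the dominant point with
unitary part $\eta_i$. The atom $ws\cdot q^{-2\rho}$ arises in (\ref{mom}) only
from the pair $(w,0)$. So it has non-zero mass. The point $s$ itself is
dominant, so $H_0$ occurs. The module $H_i$ is infinite dimensional because
some $K_p^2$ is negative on it.

Finally, let $d$ be the density of $\omega$. By (\ref{kms}), $K_{2\rho}d$
commutes with $B$ on each $H_i$, so it is a scalar there.
\end{pf}

\section{The groupoid}\label{4}

We now pass from the action $\Gamma$ to the groupoid. This section follows the
pattern of \cite{DC2}, where $N$ is a factor.

\subsection{The algebra and its comultiplication}

Put $H=\bigoplus_i\overline{H_i}$, and let $1_i$ be the projection onto the
$i$-th summand. The letters $a,b,c$ run over an orthonormal weight basis of
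$H$. We write $e_{ab}$ for the matrix units, $d_a$ for the eigenvalues of $d$,
and $o_j$ for the highest vector of $H_j$. With $p=\sum_je_{o_jo_j}$ define
$$\K=\Gamma(p)(H\otimes L^2),\qquad \G=\Gamma(p)(B(H)\otimes M)\Gamma(p),$$
$$l_i=(1_i\otimes1)\Gamma(p),\qquad r_j=\Gamma(e_{o_jo_j}).$$
Let $\mathcal L$ be the corner of $B(H\oplus\C)\otimes M$ cut out by
$\Gamma(p)\oplus1$. Its diagonal blocks are $\G$ and $M$. Denote its block of
operators $L^2\to\K$ by $\Q$. For $a\in H_i$ and $b\in H_j$ put
$$x_{ab}=\Gamma(e_{o_jb})(a\otimes1)\in l_ir_j\Q,\qquad
X=\sum_{a,b}e_{ba}\otimes x_{ab}.$$
It is immediate from the definition that for $e\in N$
\begin{equation}\label{X}
X^*X=1,\quad XX^*=\Pi:=\sum_j1_j\otimes r_j,\quad
X(1_i\otimes1)=(1\otimes l_i)X,\quad \Gamma(e)=X^*(e\otimes1)X.
\end{equation}
Hence $M$ and the $x_{ab}$ generate $\mathcal L$. The subspace
$\D_{ij}={\rm span}\{x_{ab}\OO\Omega\;|\;a\in H_i,\ b\in H_j\}$ is dense in
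$l_ir_j\K$. Note also that $h(x_{ab}^*x_{ab})=\omega(e_{bb})=d_b$.

\begin{proposition}\label{comult}
The comultiplication of $M$ extends to a normal injective coassociative
$*$-homomorphism $\Delta:\mathcal L\to\mathcal L\otimes\mathcal L$ with
$\Delta(x_{ab})=\sum_cx_{ac}\otimes x_{cb}$. Its restriction to $\G$ satisfies
axiom ii).
\end{proposition}

\begin{pf}
By (\ref{X}), $X_{13}X_{12}$ is an isometry with range projection
$\Pi_{13}\sum_k1\otimes r_k\otimes l_k$. It implements the homomorphism
$(\Gamma\otimes\id)\Gamma=(\id\otimes\Delta)\Gamma$ of $N$. Therefore
$$\Xi=\sum_j(o_j^*\otimes1\otimes1)X_{13}X_{12}$$
is a partial isometry with $\Xi^*\Xi=(\id\otimes\Delta)\Gamma(p)$ and
$\Xi\Xi^*=\sum_kr_k\otimes l_k$. Define $\Delta$ on $\mathcal L$ as
$\id\otimes\Delta$ followed by conjugation with $\Xi\oplus1$. This is a normal
injective $*$-homomorphism, and $(\id\otimes\Delta)X=X_{13}X_{12}$.
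Coassociativity and the formulas for $\Delta(l_i)$, $\Delta(r_j)$ are then
checked on the generators.
\end{pf}

\subsection{The antipode}

\begin{proposition}\label{anti}
The map $\theta$ extends to an antilinear $*$-automorphism of $\mathcal L$
with
$$\theta(x_{ab})=(d_b/d_a)^{1/2}x_{ba},\qquad \theta(l_i)=r_i,\qquad
\Delta\theta=(\theta\otimes\theta)\Delta^{\rm op}.$$
\end{proposition}

\begin{pf}
For $e,e'\in N$ put $[e',e]=(\omega\otimes\id)((e'^*\otimes1)\Gamma(e))$. For
$e,e'\in B$ these are matrix coefficients of finite dimensional unitary
corepresentations in $L^2(N,\omega)$. So for weight vectors (\ref{cpt}) gives
$$\theta[e',e]=(\varkappa_e/\varkappa_{e'})^{1/2}[e,e'].$$
The norm of $[e',e]$ is at most the product of the $L^2$-norms of $e$ and
$e'$. Hence the formula holds for all weight vectors in $N$. Now
$[e_{aa'},e_{bb'}]=d_{a'}x_{ab}^*x_{a'b'}$ and
$\varkappa_{e_{bb'}}=d_b/d_{b'}$. Thus
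$$\theta(x_{ab}^*x_{a'b'})=\Big(\frac{d_bd_{b'}}{d_ad_{a'}}\Big)^{1/2}
x_{ba}^*x_{b'a'}.$$
If $a,a'$ or $b,b'$ lie in different summands, both sides are zero. It follows
that
$$x_{ab}m\Omega\mapsto(d_b/d_a)^{1/2}x_{ba}\theta(m)\Omega$$
defines an antiunitary operator on $\K$, which maps $l_ir_j\K$ onto
$l_jr_i\K$. Together with $m\Omega\mapsto\theta(m)\Omega$ it implements the
extension. The last identity is checked on the generators.
\end{pf}

Apply $\theta$ to the entries of $X$. We find that the matrix
$Y=\sum e_{ab}\otimes(d_a/d_b)^{1/2}x_{ab}$ satisfies
\begin{equation}\label{Y}
Y^*Y=1,\qquad Y(1_j\otimes1)Y^*=\sum_i1_i\otimes l_ir_j.
\end{equation}

\subsection{The Haar weight}

Consider the weight $\psi=\Tr(d^{-1}\cdot)\otimes h$ on $B(H)\otimes M$. By
(\ref{cpt}), $\sigma^h_\tau$ is the translation by $K_{-2\rho}^{\ii\tau}$ on
both sides. This torus element acts on $N$ as $\Ad d^{\ii\tau}$. Hence
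$\sigma^\psi_\tau\Gamma=\Gamma\,\Ad d^{\ii\tau}$. In particular the $r_j$ and
$l_i$ lie in the centralizer of $\psi$, and
$$\varphi(g)=\sum_jd_{o_j}^{-1}\psi(r_jgr_j)$$
is a normal faithful semifinite weight on $\G$ which has them in its
centralizer. By the definition of $x_{ab}$, the modular group $\sigma$ of
$\varphi\oplus h$ on $\mathcal L$ satisfies
\begin{equation}\label{mod}
\sigma_\tau(x_{ab})=(d_ad_b)^{-\ii\tau}x_{ab}.
\end{equation}

\begin{proposition}\label{haar}
The weight $\varphi$ satisfies (\ref{inv}), and $\varphi(l_ir_j)=\infty$.
\end{proposition}

\begin{pf}
Equip $B(H)\otimes\mathcal L$ with the weight
$(\Tr(d\,\cdot)\otimes\varphi)\oplus\psi$. By (\ref{mod}), $X$ lies in its
centralizer. Therefore
\begin{equation}\label{transp}
\psi(X^*AX)=(\Tr(d\,\cdot)\otimes\varphi)(A)\qquad
\mbox{for } 0\le A\in\Pi(B(H)\otimes\G)\Pi.
\end{equation}
Let $g\ge0$ with $\varphi(g)<\infty$. Let $z=(\varphi\otimes\id)\Delta(g)$,
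an element of the extended positive part of $\G$. It commutes with the $l_k$,
because $\Delta(g)$ is supported under $\sum r_k\otimes l_k$ and the $r_k$ lie
in the centralizer.

Let $e=vv^*$, where $v\in H$ is a finite combination of basis vectors. Apply
$\psi\otimes\id$ to the identity
$$(\id\otimes\Delta)\big(X^*(e\otimes g)X\big)=
X_{12}^*\,\big[X_{13}^*(e\otimes\Delta(g))X_{13}\big]\,X_{12}.$$
On the left use the invariance of $h$ and then (\ref{transp}). On the right
the expression in brackets is supported under $\Pi_{12}$, so (\ref{transp})
applies in the first two legs. We get
$$\sum_j\Tr(d\,1_je)\,\varphi(r_jgr_j)\cdot1=
(\Tr(d\,\cdot)\otimes\id)\big(X^*(e\otimes z)X\big).$$
This says that the quadratic forms $Y^*(1\otimes z)Y$ and
$\sum_j\varphi(r_jgr_j)1_j\otimes1$ agree on the vectors
$d^{1/2}\bar v\otimes v'$, $v'\in L^2$. By polarization they agree on the span
of these vectors. The first form is lower semicontinuous and the second is
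bounded, so the first is bounded too, and they agree everywhere. Conjugating
by $Y$ and using (\ref{Y}) we obtain $l_izl_i=\sum_j\varphi(r_jgr_j)l_ir_j$.
This proves the second formula in (\ref{inv}).

The weight $(\varphi\oplus h)\circ\theta$ agrees with $h$ on $M$. Its modular
group is $\theta\sigma_{-\tau}\theta$, which equals $\sigma_\tau$ by
(\ref{mod}). So the Connes cocycle of $\varphi\theta$ with respect to
$\varphi$ fixes every $x_{ab}$, and $\varphi\theta=\varphi$. The first formula
in (\ref{inv}) now follows from the second and Proposition \ref{anti}.

Finally, (\ref{mod}) gives
$\varphi(x_{ab}x_{ab}^*)=(d_ad_b)^{-1}h(x_{ab}^*x_{ab})=d_a^{-1}$. Hence
$\varphi(l_ir_j)=\sum_{a\in H_i}d_a^{-1}=\infty$.
\end{pf}

\noindent{\bf Remark.} The algebra $M$ is of type I. Its centre is $L^\infty$
of the compact torus, on which torus translations act ergodically \cite{RY}.
The algebra $\G$ is Morita equivalent to $M$, so it is of type I with the
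same centre. The right support of $l_ir_j\Q$ is invariant under torus
translations. Hence every $l_ir_j$ has central support $1$, and $\G$ is not the
direct sum of its corners.

\section{The coordinates}\label{5}

It remains to prove parts ii) and iii) of Theorem \ref{main}. From now on $R$
acts on $V\otimes\bigoplus_iH_i$. It is unbounded, but it preserves the finite
dimensional total weight spaces. All identities which involve $R$ are
understood entrywise, and each entry is then a finite sum.

\subsection{Two identities for finite matrices}

We regard $L^2$ as a subspace of the product of its isotypic components. The
operators $\partial_\xi$ and the multiplications by $\OO$ act on this product.
Let $N_0\subset N$ be the span of the matrix units. It is stable under $\ad$.

\begin{lemma}\label{smooth}
For $e\in N_0$ and $\xi\in U$
\begin{equation}\label{key}
\partial_\xi\Gamma(e)=\Gamma(\ad_\xi e),\qquad
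R\,u\,\Gamma(R^{-1}eR)\,u^*R^{-1}=\Gamma(e).
\end{equation}
\end{lemma}

\begin{pf}
First let $e\in B$. Then the first identity is (\ref{coact}). For the second,
put $J(e)=R^{-1}(1\otimes e)R$. Since
$(\id\otimes\Delta)R^{-1}=R_{12}^{-1}R_{13}^{-1}$ and
$(\id\otimes S)R^{-1}=R$, we have $J(e)=(\id\otimes\ad)(R^{-1})(e)$. From
$R\Delta=\Delta^{\rm op}R$ we get
$$\Delta(\xi_{(1)})\,J(e)\,\Delta(S\xi_{(2)})=J(\ad_\xi e).$$
This is the identity $u\,\Gamma(J(e))\,u^*=R^{-1}\Gamma(e)R$, evaluated at
$\xi$.

Now let $e\in N_0$. Let $P$ be the projection of $N$ onto a finite sum of
isotypic components. It is orthogonal with respect to $\omega$. The functional
$\omega$ is $\ad$-invariant on $B$. It is also $\ad$-invariant on $N_0$, being
a multiple of the $q$-trace on each summand. Since $BN_0\subset N_0$, the
pairing $\omega(e'e)$ is invariant both on $B\times B$ and on $B\times N_0$.
Hence $P\,\ad_\xi e=\ad_\xi Pe$, and so $(\id\otimes P)J(e)=J(Pe)$.

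Pair an entry of (\ref{key}) with $h(f\,\cdot)$, where $f\in\OO$. Only finitely
many isotypic components of $e$, $\ad_\xi e$ and $J(e)$ contribute. So we may
replace $e$ by $Pe\in B$ with $P$ large, and the first case applies.
\end{pf}

\subsection{The representation}

Let $\mathfrak F$ be the free right $\OO$-module with basis $\{x_{ab}\}$, and
let $\Q_0$ be its image in $\Q$. Products $x'^*x\in M$ of elements of
$\mathfrak F$ are computed in $\Q$. Define right $\OO$-linear operators
$\pi(f)$ on $\mathfrak F$ by
\begin{equation}\label{pi}
\pi(u^*)X=R\,X\,u^*R^{-1}.
\end{equation}
The entry of the left-hand side in row $(k,b)$ and column $(l,a)$ is
$\pi(u_{lk}^*)x_{ab}$. The formula is natural in $V$, so it defines $\pi(f)$
for all $f\in\OO$. The identity $(\Delta\otimes\id)R=R_{13}R_{23}$ shows that
$\pi$ is a unital homomorphism. It preserves the part of $\mathfrak F$ with
given $i,j$.

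\begin{proposition}\label{star}
On the $(i,j)$ part one has $x'^*\,\pi(f)x=(\pi(f^\dagger)x')^*x$, with
$\dagger$ given by (\ref{dag}). Hence $\pi$ descends to $\Q_0$ and defines a
$*$-representation of $\OO(G_{ij})$ on $\D_{ij}$.
\end{proposition}

\begin{pf}
By (\ref{X}) and (\ref{coact}), $Xu^*$ commutes with $Z=R_{21}R$. So in $\Q$
the right-hand side of (\ref{pi}) also equals $R_{21}^{-1}Xu^*R_{21}$. Take
adjoints and use (\ref{Rstar}):
$$(\pi(u^*)X)^*=\eta_i^{-1}\,R\,u\,X^*R^{-1}\,\eta_j.$$
For a generator $x'$ define $x'^*\cdot f$ by $X^*\cdot u=RuX^*R^{-1}$. The last
formula then reads $(\pi(f^\dagger)x')^*=x'^*\cdot f$.

The second identity in (\ref{key}) says that
$(X^*\cdot u)\,e\,(\pi(u^*)X)=X^*eX$ for all matrix units $e\in N$. In other
words,
$$\sum(x'^*\cdot f_{(1)})\,\pi(Sf_{(2)})x=\varepsilon(f)\,x'^*x$$
for generators $x$. By right linearity this holds for all $x\in\mathfrak F$.
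Therefore
$$x'^*\cdot f\;x=\sum(x'^*\cdot f_{(1)})\,\pi(Sf_{(2)})\pi(f_{(3)})x=
x'^*\,\pi(f)x.$$
This proves the formula for generators $x'$, and so for all $x'$. If $x$ is
zero in $\Q$, the formula shows that $\pi(f)x$ is orthogonal to everything.
\end{pf}

Thus $\pi(f)$ is closable. The graph projection of its closure is the supremum
of the range projections of the bounded columns $\binom{x}{\pi(f)x}$, where
$x\in\Q_0$. It lies in $M_2(\G)$. So the closure of $\pi(f)$ and its adjoint
are affiliated with $\G$.

\begin{proposition}\label{faith}
The representation $\pi$ is faithful on each $\D_{ij}$.
\end{proposition}

\begin{pf}
Let $U$ act on $\mathfrak F$ by $\partial_\xi X=S(\xi)X$, and on the conjugate
module by $\partial_\xi X^*=X^*\xi$. Extend both actions to multiples by $\OO$
using the Leibniz rule. The first identity in (\ref{key}) gives
\begin{equation}\label{leib}
\partial_\xi(x'^*x)=\sum\partial_{\xi_{(1)}}(x'^*)\,\partial_{\xi_{(2)}}(x).
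\end{equation}
Hence
$x'^*\partial_\xi x=\sum\partial_{\xi_{(2)}}
\big(\partial_{S^{-1}\xi_{(1)}}(x'^*)\,x\big)$, and the action descends to
$\Q_0$. From (\ref{pi}) and $R\Delta=\Delta^{\rm op}R$ we get
$$\partial_\xi(\pi(f)x)=\sum\pi(\partial_{\xi_{(1)}}f)\,
\partial_{\xi_{(2)}}x.$$
So the kernel of $\pi$ on $\D_{ij}$ is an ideal which is stable under all
$\partial_\xi$. If it is non-zero, it contains some $f$ with
$\varepsilon(f)\neq0$. It then contains $\sum f_{(1)}Sf_{(2)}=\varepsilon(f)1$.
This is impossible, since $\D_{ij}\ne0$.
\end{pf}

\subsection{Comultiplication of the coordinates}

Assign to $x_{ab}u_{kl}^*$ the {\it biweight} $(\wt a+\wt k,\ \wt b+\wt l)$.
The products $x'^*x$ are eigenvectors of left and right torus translations,
and $h$ is invariant under these. So distinct biweights in $\D_{ij}$ are
orthogonal. The operator $\pi(f)$ shifts biweights in the same way as right
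multiplication by $f$.

\begin{proposition}
Part iii) of Theorem \ref{main} holds.
\end{proposition}

\begin{pf}
Let $A$ be the closure of $\pi(f^\dagger)$, so that
$\Delta(\hat f)=\Delta(A)^*$. We described the graph projection of $A$ above,
and $\Delta$ is normal. Hence the vectors $\Delta(x_{ab})v$ with
$v\in\OO\Omega\odot\OO\Omega$ span a core of $\Delta(A)$, and
$$\Delta(A)\Delta(x_{ab})v=\Delta(\pi(f^\dagger)x_{ab})v.$$
Mark the two tensor factors by superscripts. By (\ref{pi}) and Proposition
\ref{comult},
$$\Delta(\pi(u^*)X)=R\,(Xu^*)^{(2)}(Xu^*)^{(1)}R^{-1}.$$
The middle product is a sum over a basis of $V\otimes H$. Apply an entry of
this matrix to $v$, and take the scalar product with
$v'\in\D_{ik}\odot\D_{kj}$. By orthogonality of biweights, only finitely many
weight spaces of $V\otimes H$ contribute. On these we may insert $R^{-1}R$,
which turns the product into $(\pi(u^*)X)^{(2)}(\pi(u^*)X)^{(1)}$. Consequently
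$$\langle\Delta(A)\Delta(x_{ab})v,v'\rangle=
\sum_c\sum\big\langle(\pi(f_{(1)}^\dagger)x_{ac}\otimes
\pi(f_{(2)}^\dagger)x_{cb})v,v'\big\rangle,$$
with finitely many non-zero terms. By Proposition \ref{star} this equals
$\langle\Delta(x_{ab})v,\sum(\pi(f_{(1)})\otimes\pi(f_{(2)}))v'\rangle$. So $v'$
lies in the domain of $\Delta(A)^*$, and the required formula holds.
\end{pf}

This completes the proof of Theorem \ref{main}.

\section{An application: the quantum unit ball}\label{6}

Let $G_0=SU(n,1)$, with $\alpha_0$ the $n$-th simple root. Recall from
\cite{SZ} that the quantum ball is given by generators $z_1,\ldots,z_n$ and the
relations
\begin{equation}\label{ball}
\begin{gathered}
z_kz_l=qz_lz_k\ \ (k<l),\qquad z_k^*z_l=qz_lz_k^*\ \ (k\ne l),\\
z_l^*z_l=q^2z_lz_l^*+(1-q^2)\Big(1-\sum_{k>l}z_kz_k^*\Big).
\end{gathered}
\end{equation}
Its invariant integral is a multiple of $\Tr(K_{-2\rho}\,\cdot)$ in the Fock
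representation, where $z_k$ has weight $\alpha_k+\ldots+\alpha_n$.

On $V=\C^{n+1}$ the element $\eta$ acts as a multiple of
${\rm diag}(1,\ldots,1,-1)$. Let $\eta_{0'}$ be the same multiple of
${\rm diag}(-1,1,\ldots,1)$. We work in the component $G_{0'0}$. Off-diagonal
components of this kind are already used, under the name $w_0G_0$, in the
algebraic theory of quantum matrix balls; see \cite{BK,V}.

\begin{theorem}\label{ballthm}
The corner of $\G$ cut out by $l_{0'}r_0$ contains operators
$z_k=\hat u_{1,n+1}^{\,-1}\hat u_{1k}$, $k\le n$, which satisfy (\ref{ball})
and form a multiple of the Fock representation. On the type I factor which they
generate, $\varphi$ is a finite positive multiple of the invariant integral.
\end{theorem}

\begin{pf}
{\it Step 1: the operators $z_k$.} Put $t_k=u_{1k}$ and $t=t_{n+1}$. In
$\OO(G_{0'0})$ we have $t^\dagger=t^*$ and $t_k^\dagger=-t_k^*$ for $k\le n$.
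The standard relations of the quantum sphere \cite{VS} become
$$t_kt_l=qt_lt_k\ \ (k<l),\qquad t_k^\dagger t_l=q^{-1}t_lt_k^\dagger\ \
(k\ne l),\qquad t^\dagger t=tt^\dagger=1+\sum_{k\le n}t_kt_k^\dagger,$$
$$t_l^\dagger t_l=t_lt_l^\dagger+(q^{-2}-1)\Big(tt^\dagger-
\sum_{l<k\le n}t_kt_k^\dagger\Big)\qquad(l\le n).$$
For $x$ of biweight $(\mu',\mu)$ put
$\deg x=-{\rm Re}\,((\varpi_1,\mu')+(\varpi_n,\mu))$. Take the module with
highest weight $\varpi_n$ in (\ref{pi}), and consider the entry in the highest
row and the lowest column. There only the diagonal parts of $R$ and $R^{-1}$
contribute. The same computation applies to the commutation of $t$ with $\OO$.
We obtain
\begin{equation}\label{tx}
\pi(t)x=\epsilon\,q^{-\deg x}\,xt,
\end{equation}
with a constant $\epsilon$ of modulus $1$.

The element $t$ is normal, has degree $0$, and lies in the centralizer of $h$.
So right multiplication by $t$ is a bounded normal operator on $\K$ which
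preserves degrees. Thus $\hat t$ is normal, and it is bounded on each closed
degree space. By the relations above, $|\hat t|\ge1$, and $\pi(t_k)$ and
$\pi(t_k^\dagger)$ are bounded on each degree space too. So all the relations
hold on the algebraic sum of the degree spaces, where $\hat t$ is invertible.
Direct substitution gives (\ref{ball}) and
$$y:=1-\sum_kz_kz_k^*=|\hat t|^{-2}.$$
In particular the $z_k$ are bounded and belong to $\G$.

The operator $y$ is injective, $0\le y\le1$, and $z_k^*y=q^2yz_k^*$. So the
$z_k^*$ vanish on the spectral subspace of $y$ for $(q^2,1]$, and $y=1$ there.
By induction the spectrum of $y$ consists of $0$ and the powers of $q^2$, and
each eigenspace is generated from the previous one by the $z_k$. Hence the
representation is a multiple of the Fock representation. The vacuum projection
is the spectral projection $f_0$ of $y$ at $1$.

By (\ref{cpt}) and (\ref{mod}), $\sigma_\tau$ acts on the $z_k$ as
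$\Ad K_{-2\rho}^{\ii\tau}$. So it only remains to show that
$\varphi(f_0)<\infty$.

{\it Step 2: finiteness.} Let $M^K\subset M$ be the algebra of elements
invariant under right translations by $U_q\mathfrak k$. This is the von Neumann
algebra of the quantum projective space. It is a type I factor in which $tt^*$
is compact and injective \cite{VS}. Let $p_0$ be the spectral projection of
$tt^*$ for its largest eigenvalue $q^{2m_0}$. By (\ref{tx}) and $|\hat t|\ge1$,
there are no non-zero vectors of degree less than $m_0$. Also, $f_0xp_0\Omega$
has degree $m_0$ for every $x\in\Q$.

Fix $a\in H_{0'}$ and put $x_0=f_0x_{ao_0}$. By (\ref{tx}), $x_0=x_{ao_0}p'$
with $p'$ a spectral projection of $tt^*$ for a single eigenvalue, or zero. The
projection $e_{o_0o_0}$ commutes with $U_q\mathfrak k$. So $x_0^*x_0$ lies in
the finite dimensional algebra $p'M^Kp'$. Hence $x_0$ has closed range. Its
range projection $f'\le f_0$ is dominated by a multiple of $x_0x_0^*$, and
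(\ref{mod}) gives $\varphi(f')<\infty$. We show that $f'=f_0$.

Consider the Hopf subalgebra generated by $U_q\mathfrak k$ and $F_n$, and its
projection onto $U_q\mathfrak k$. Let $A^-$ be the algebra of right
coinvariants of this projection. The subalgebra equals
$A^-\cdot U_q\mathfrak k$ by \cite{R}, so $H_0=A^-o_0$. For $\xi\in A^-$, the
second legs of $\Delta(\xi)-\xi\otimes1$ strictly lower the degree in $\Q_0$.
They therefore kill every element of degree $m_0$. By (\ref{leib}),
$$\partial_\xi(x_{ao_0}^*v)=\sum_b\langle\xi o_0,b\rangle\,x_{ab}^*v$$
for $v\in\D_{0'0}$ of degree $m_0$. Each isotypic component of either side is
continuous in $v$. So the identity holds for all $v\in l_{0'}r_0\K$ of degree
$m_0$.

Take $v=(f_0-f')xp_0\Omega$ with $x\in\Q$. Then $x_{ao_0}^*v=x_0^*v=0$. Hence
$x_{ab}^*v=0$ for all $b\in H_0$, and (\ref{Y}) gives $v=0$. Thus
$(f_0-f')\Q p_0=0$. Since $M^K$ is a factor, $p_0$ has central support $1$ in
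$M$. Therefore $f_0=f'$.
\end{pf}

\section{Conclusion}

Every simple group of Hermitian type thus has a quantization with a
comultiplication and a Haar weight, provided one passes to the groupoid of all
its signatures. The general theory of \cite{L,E1} then supplies a regular
representation, a dual groupoid and Pontryagin duality. For the unit ball, the
invariant integral on which the Berezin calculus of \cite{SZ} rests is a
restriction of this Haar weight.

We do not claim that there is a locally compact quantum {\it group} attached to
$G_0$. We have not proved that the coordinates generate each corner
$l_ir_j\G l_ir_j$, nor that the properties in Theorem \ref{main} determine $\G$
uniquely. Theorem \ref{ballthm} is proved for the unit ball only. A natural
next problem is to decompose the regular representation of $\G$.

\end{document}
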